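\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection-\Alph{subsection}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\TT}{\mathsf T}
\newcommand{\dS}{\delta S}
\newcommand{\Hcl}{H^{\rm cl}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Ground-State Energy of Mean-Field Quantum Spin Glasses\\ and its Two Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study mean-field spin glasses whose two-body couplings do not commute, such as the quantum Heisenberg spin glass and the random 2-local Hamiltonian. We prove that the ground-state energy per site converges, and we give a variational formula for the limit. The formula has two layers: a classical spin glass for the local magnetizations and, given these, a single spin in a self-consistent bath. The upper bound comes from an adaptive interpolation run in real time, where causality controls a remainder that has no sign. The lower bound comes from a cavity computation inside one pure state.
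\end{abstract}

\section{Introduction}

In the quantum spin glass of Bray and Moore \cite{BM}, $N$ spins interact in pairs through Heisenberg couplings of independent Gaussian strengths. This model is the starting point of the Sachdev--Ye theory \cite{SY,GPS}. A close relative, in which each pair of qubits carries a random two-qubit operator \cite{ES}, is a standard average case of the local Hamiltonian problem. The replica method makes detailed predictions for such systems. The first mathematical question about their ground states is whether the energy per site has a limit.

For classical spins the limit exists \cite{GT} and is given by Parisi's formula \cite{TalParisi,Pan}. The same is true for classical couplings in a transverse field \cite{Cr,AB,MW}, where a positive path integral turns the model into a classical one. When the couplings themselves do not commute, one knows universality in the law of the disorder \cite{Cr}, bounds on the energy \cite{AGK}, and bounds on the complexity of low-energy states \cite{AlGK}. The free energy of the fermionic SYK model, which has no glassy order, was found recently, first at high temperature \cite{GPSZ} and then at all temperatures \cite{He}. We know of no proof of convergence for the spin models. The difficulty is that interpolation produces a term quadratic in the time-dependent self-correlation of the spins, which lacks the required sign. In a classical model one removes it by fixing the self-overlap. Without a positive path measure this is not possible.

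We prove convergence for a class of two-body models that contains both examples above, and we identify the limit.

The method has two ideas in common with the work of Barbier, Macris and Miolane on tensor estimation \cite{BMM}, which builds on \cite{BaMa}. The first is to treat a problem in layers: conditioning on one layer leaves a simpler problem. Here the layers are the magnetizations and the quantum fluctuations around them. The second, loosely adapted from that work, is to interpolate between decoupled one-site problems and the full model along a path chosen so that the remainder cancels, whatever its sign. Here the interpolation parameter is physical time. Each spin starts coupled to a private bath. While the true couplings are switched on, the bath gives up exactly the correlations that the other spins begin to supply. The remainder then satisfies a Volterra inequality and stays small, whether or not the state being followed is stable.

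Several other ingredients have earlier sources. Splitting the energy in two in this way is the TAP approach, whose quantum version is studied non-rigorously in \cite{BC}. That the fluctuation layer concentrates well enough for a union bound over magnetizations is an idea of Subag \cite{Sub}; see also \cite{CPS}. The real-time equations are those of nonequilibrium dynamical mean-field theory \cite{Aoki}, and starting them at a stationary solution resembles Bolthausen's iteration \cite{Bol}. We pass through sparse graphs as in \cite{DMS}, and we isolate a pure state by pinning \cite{Mon,RT}.

\section{Setting and results}

\subsection{Quantum spin glasses}

Each of $N$ sites carries the space $\mathbb C^D$, a Hermitian matrix $h$, and a vector $S=(S_1,\dots,S_\ell)$ of traceless Hermitian matrices of norm at most $1$. Fix real $\ell\times\ell$ matrices $M_1,\dots,M_R$, each symmetric or antisymmetric. For $i<j$ put $M_{ij}=\sum_r g^r_{ij}M_r$ with independent standard Gaussians $g_{ij}^r$, and put $M_{ji}=M_{ij}^\top$. The Hamiltonian is
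\begin{equation}\label{H}
H_N=\sum_i h_i+\frac1{\sqrt N}\sum_{i<j}S_i\cdot M_{ij}S_j .
\end{equation}
We write $E_0(H)$ for the smallest eigenvalue of $H$, and $e_N=\EE E_0(H_N)/N$.

Let $\cM Q=\sum_rM_rQM_r^\top$ and $Q:Q'=\sum_{a,a'}Q_{aa'}Q'_{aa'}$. We assume that
\begin{equation}\label{convex}
Q:\cM Q\ge0\qquad\text{for every real matrix }Q .
\end{equation}
The Heisenberg model, for any spin or for $SU(D)$, has $R=1$ and $M_1=I$, so that $Q:\cM Q=Q:Q$. The random 2-local Hamiltonian has nine independent Pauli couplings per pair, and $Q:\cM Q=(\operatorname{tr}Q)^2$. Both satisfy \eqref{convex}, with any $h$.

\subsection{Variational formula for the ground-state energy}

\subsubsection*{1) The classical layer}
For $u_1,\dots,u_N\in[-1,1]^\ell$ let $\Hcl_N(u)=N^{-1/2}\sum_{i<j}u_i\cdot M_{ij}u_j$. Given a probability measure $\mu$ on $[-1,1]^\ell$, take points $u_i$ whose empirical law tends to $\mu$ and set
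\[
\cP(\mu)=\lim_{N\to\infty}\frac1N\,\EE\min_{\text{permutations }\varsigma}\Hcl_N(u_{\varsigma(1)},\dots,u_{\varsigma(N)}).
\]
This is the ground-state energy of a classical vector spin glass. The limit exists by Lemma~\ref{classical}, the only place where \eqref{convex} is used.

\subsubsection*{2) The quantum layer}
Fix $\beta>0$. Let $\cK_\beta$ be the cone of thermal kernels
\[
\Delta(z)=\int e^{-i\omega z}\nu(d\omega),\qquad -\beta\le\operatorname{Im}z\le0,
\]
where $\nu$ is a finite measure with values in positive semidefinite $\ell\times\ell$ matrices and $\nu(-d\omega)=e^{-\beta\omega}\nu(d\omega)^\top$. Write $\Delta[\tau]=\Delta(-i\tau)$ and $\|\Delta\|=\sup_{0\le\tau\le\beta}|\Delta[\tau]|$. The cone is closed in this norm. It is stable under $\cM$ and under multiplication by scalar thermal kernels. We denote by $B\in\cK_\beta$ the kernel with $\nu(d\omega)=I\,\mathbf 1_{|\omega|\le1}\,d\omega/(1+e^{-\beta\omega})$.

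Consider one spin in a static field $x\in\RR^\ell$, coupled to a Gaussian bath with kernel $\Delta$. Put $h_x=h+x\cdot S$ and $S(\tau)=e^{\tau h_x}Se^{-\tau h_x}$. Its thermal averages are $\langle X\rangle_x=Z_x(X)/Z_x(1)$, where
\begin{equation}\label{imp}
Z_x(X)=\Tr\Big[e^{-\beta h_x}\,\TT\,X\exp\Big(\frac12\int_0^\beta\!\!\int_0^\beta\sum_{a,a'}\Delta_{aa'}(\tau,\tau')S_a(\tau)S_{a'}(\tau')\,d\tau\,d\tau'\Big)\Big].
\end{equation}
Here $\TT$ puts larger times on the left, and $\Delta_{aa'}(\tau,\tau')=\Delta_{a'a}(\tau',\tau)=\Delta_{aa'}[\tau-\tau']$ for $\tau>\tau'$. The exponential stands for its power series, which converges absolutely by H\"older's inequality. Define
\[
m_x=\langle S\rangle_x,\qquad C_x[\tau]=\langle S(\tau)S(0)^\top\rangle_x-m_xm_x^\top .
\]
By Lemma~\ref{one}, $C_x\in\cK_\beta$. For a probability measure $\pi$ on $\RR^\ell$ with a finite first moment, set
\[
C=\int C_x\,\pi(dx),\qquad F=C:\cM C,\qquad \mu=\text{the law of $m_x$ under $\pi$}.
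\]
We call $(\beta,\pi,\Delta)$ \emph{admissible} if $\Delta-\cM C-\epsilon B\in\cK_\beta$ for some $\epsilon>0$. In words, the bath strictly contains the one that the other spins would generate. The \emph{potential} is
\begin{equation}\label{pot}
\cE(\beta,\pi,\Delta)=\cP(\mu)+\int\langle h\rangle_x\,\pi(dx)-\frac12\int_0^\beta\big(F[\tau]-F[\beta/2]\big)\,d\tau .
\end{equation}

\begin{theorem}[Ground-state energy]\label{main}
Assume \eqref{convex}. In expectation and almost surely,
\[
\lim_{N\to\infty}\frac{E_0(H_N)}N=\inf_{(\beta,\pi,\Delta)\ \rm admissible}\cE(\beta,\pi,\Delta).
\]
Moreover, for each $\beta\ge1$ there is an admissible triple that solves $\Delta=\cM C+\beta^{-2}B$ and whose potential is within $c\beta^{-1/3}$ of the limit. The constant $c$ depends only on the model.
\end{theorem}

\begin{remark}
If $h$ and the $S_a$ all commute, then $F$ is constant and the last term of \eqref{pot} vanishes. That term is the energy gained by quantum fluctuations. The theorem does not need the self-consistency equation to have a unique solution, nor any information on how replica symmetry is broken.
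\end{remark}

\begin{remark}
We do not prove convergence of the free energy at positive temperature. The parameter $\beta$ in the formula is auxiliary. At a fixed temperature exponentially many metastable states may contribute, and our argument constructs one state without counting them. We also do not treat interactions of three or more spins.
\end{remark}

\section{Proofs}

The function $g\mapsto E_0(H_N)$ is Lipschitz with constant $c\sqrt N$. By Gaussian concentration it is enough to study $e_N$, and Theorem~\ref{main} follows from two matching bounds.

\begin{proposition}[Upper bound]\label{upper}
Every admissible triple satisfies $\limsup_Ne_N\le\cE(\beta,\pi,\Delta)$.
\end{proposition}

\begin{proposition}[Lower bound]\label{lower}
For every $\beta\ge1$ there is an admissible triple with $\Delta=\cM C+\beta^{-2}B$ and $\cE(\beta,\pi,\Delta)\le\liminf_Ne_N+c\beta^{-1/3}$.
\end{proposition}

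The auxiliary Lemmas~\ref{classical}--\ref{persist} are proved in the appendix.

\subsection{Building the quantum layer: Proof of Proposition~\ref{upper}}

\subsubsection*{1) The interpolating model}

Fix a smooth even probability density $q$ supported in $[-1,1]$ and nonincreasing on $[0,1]$. For $w>0$ put $q_w(\omega)=q(\omega/w)/w$ and
\begin{equation}\label{vL}
v(t)=\int e^{-i\omega t}q_w(\omega)\,d\omega,\qquad L_w(z)=\int e^{-i\omega z}e^{\beta(w+\omega)/2}q_w(\omega)\,d\omega .
\end{equation}
The ramp $v$ is real, even and rapidly decreasing, and $v(0)=1$. The function $L_w$ is a scalar thermal kernel, and $L_w\to1$ uniformly on $-i[0,\beta]$ as $w\to0$.

By Lemma~\ref{persist}, an admissible triple can be approximated by triples in which $w$ is small, $\pi$ has a finite support $\mathcal X$, and
\begin{equation}\label{dom}
\Delta-L_w\,\cM C\in\cK_\beta .
\end{equation}
The potential is continuous in $(\pi,\Delta)$ by Lemmas~\ref{classical} and~\ref{one}. It therefore suffices to assume \eqref{dom} and prove $\limsup e_N\le\cE+c_\beta w^2$. In this subsection other constants $c$ may depend on the triple and on $w$.

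The interpolation path is the kernel
\begin{equation}\label{path}
\Lambda(t,t')=\Delta(t-t')-v(t)v(t')\,\cM C(t-t'),\qquad t,t'\in\RR .
\end{equation}
It is positive semidefinite. Indeed, $L_w-v$ has a nonnegative Fourier transform, and $v(t-t')-v(t)v(t')$ is the covariance of $e^{-i\omega t}$ under $q_w$. The claim follows from \eqref{dom} and the Schur product theorem.

A \emph{Gaussian field} with kernel $\Lambda$ is $\phi_a(t)=\mathfrak a(\xi_a(t))+\mathfrak a^*(\xi_a(t))$, acting on the bosonic Fock space over the span of vectors with $\langle\xi_a(t),\xi_{a'}(t')\rangle=\Lambda_{aa'}(t,t')$. A \emph{site of label} $x\in\mathcal X$ consists of a spin, an idle copy of $\mathbb C^D$, and a private field $\phi$ with kernel \eqref{path}. Its Hamiltonian is
\[
h^x(t)=h+\tilde x\cdot S+\dS\cdot\phi(t),\qquad \dS=S-m_x,\qquad \tilde x=x-\Big(\int_0^\beta\Delta[\tau]\,d\tau\Big)m_x .
\]
The shift from $x$ to $\tilde x$ compensates in \eqref{imp} for coupling the bath to $\dS$ instead of $S$.

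\begin{lemma}[Initial state]\label{init}
For each $x$ and $t_0$ there is a unit vector $\Psi_x$ of the site with the following property. Start the site in $\Psi_x$ at time $-t_0$, and couple it through $\dS$ to a second Gaussian field, in its vacuum, with kernel $v(t)v(t')\cM C(t-t')$. Then as $t_0\to\infty$, uniformly in $t,t'\ge-t_0$,
\[
\langle\dS(t)\rangle\to0,\qquad\langle h(t)\rangle\to\langle h\rangle_x,\qquad\langle\dS(t)\dS(t')^\top\rangle-C_x(t-t')\to0 .
\]
\end{lemma}

\begin{proof}
Let $\xi,\xi',\xi^\Delta$ represent the kernels $\Lambda$, $\cM C$ and $\Delta$. By \eqref{path}, the map
\[
\iota:\ \xi^\Delta(s)\mapsto\big(\xi(s-t_0),\ v(s-t_0)\,\xi'(s-t_0)\big)
\]
extends to an isometry. Let $\Psi$ be the stationary vector of Lemma~\ref{one}(c). Its image under the second quantization of $\iota$ gives the three quantities exactly their limiting values.

The second component of $\iota$ tends to zero on each $\xi^\Delta(s)$ as $t_0\to\infty$, hence strongly. So the projection of this image on the vacuum of the second field has norm tending to $1$. Let $\Psi_x$ be that projection, normalized. The observables are bounded, so their averages change by $o(1)$ at all times.
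\end{proof}

We run the interpolation on a sparse graph. Include each pair with probability $d/N$, then delete all edges at vertices of degree above $2d$. Call the result $G$. Give each edge the matrix $M_{ij}=\sum_rs^r_{ij}M_r$ with independent uniform signs $s^r_{ij}$. Define $H_G$ and $\Hcl_G$ like $H_N$ and $\Hcl_N$, with the sum over edges and $d^{-1/2}$ in place of $N^{-1/2}$. A \emph{labeling} is a vector $\mathbf x\in\mathcal X^N$ whose frequencies are $\pi$, up to a fixed rounding. We write $m_{\mathbf x}=(m_{x_i})_i$. As $N\to\infty$ and then $d\to\infty$,
\begin{equation}\label{univ}
\frac1N\EE E_0(H_G)-e_N\to0,\qquad \frac1N\EE\min_{\mathbf x}\Hcl_G(m_{\mathbf x})\to\cP(\mu).
\end{equation}
This is Lindeberg's argument. Replace each minimum by the free energy at inverse temperature $\theta$, at a cost $cN/\theta$. Its third derivatives in one bond are at most $c\theta^2$. Before the deletions the bonds have the same first two moments as in \eqref{H}, so exchanging them one at a time costs $cN\theta^2(d^{-1/2}+N^{-1/2})$. The expected number of deleted edges is at most $Nde^{-cd}$.

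With probability tending to one, $G$ has two further properties. For each fixed $k$, all but $o(N)$ vertices have a tree as their neighborhood of radius $k$. Also, for every set $V$ of vertices,
\begin{equation}\label{mix}
\frac1N\sum_i\Big|\frac{\#\{j\in V:\ j\sim i\}}d-\frac{|V|}N\Big|\le\frac c{\sqrt d}.
\end{equation}
To see \eqref{mix}, apply Bernstein's inequality and a union bound over $V$ and over the $2^N$ signs of the summands. We fix such a graph, and $\EE_s$ denotes the average over the edge signs.

Given a labeling, start from $\bigotimes_i\Psi_{x_i}$ at time $-t_0$ and evolve up to time $0$ with
\begin{equation}\label{Ht}
H(t)=\sum_ih_i^{x_i}(t)+\frac{v(t)}{\sqrt d}\sum_{ij\in G}\dS_i\cdot M_{ij}\,\dS_j .
\end{equation}
Let $\rho$ be the state of the $N$ spins at time $0$.

\subsubsection*{2) Adaptive interpolation}

We first compare two Gaussian environments. Couple a site through $\dS$ to an extra vacuum field with kernel $\Gamma$ or $\Gamma'$. Let $X$ be one of the observables in Lemma~\ref{init}, at times at most $t$. Then
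\begin{equation}\label{lip}
\big|\langle X\rangle_\Gamma-\langle X\rangle_{\Gamma'}\big|\le c\int_{-t_0}^t\!\int_{-t_0}^t|\Gamma-\Gamma'|(s,s')\,ds\,ds',
\end{equation}
with $c$ independent of $t_0$, $\Gamma$ and $\Gamma'$. To prove this, write the average as a Dyson series on the time contour that runs from $-t_0$ to $t$ and back. By Wick's rule, its derivative along $\theta\Gamma+(1-\theta)\Gamma'$ is
\[
-\frac12\iint(\Gamma-\Gamma')(s,s'):\big\langle\TT\,\dS(s)\dS(s')^\top X\big\rangle_\theta\,ds\,ds',
\]
where the integrals and the ordering are along the contour. This is the remainder of the interpolation. The bracket is an average of a product of bounded operators and unitaries, so it is bounded. Times after $t$ do not appear.

For comparison with \eqref{Ht}, the quantity $\Gamma-\Gamma'$ will be $v(s)v(s')$ times the difference between the true correlation of the neighbors and the trial function $\cM C$. The path \eqref{path} was chosen to make this difference vanish.

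\begin{lemma}[Sum rule]\label{sum}
Put
\[
\mathcal G(\rho)=\frac1d\sum_{ij\in G}\sum_r\big(\Tr\rho\,S_i\cdot M_rS_j-m_{x_i}\cdot M_rm_{x_j}\big)^2 .
\]
As $N\to\infty$, then $d\to\infty$, then $t_0\to\infty$, uniformly in the labeling, $\EE_s\mathcal G(\rho)/N\to0$ and
\begin{equation}\label{sumrule}
\frac1N\EE_s\big[\Tr\rho H_G-\Hcl_G(m_{\mathbf x})\big]\to\int\langle h\rangle_x\,\pi(dx)+\int_0^\infty v(t)\operatorname{Im}F(t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
We use the Lieb--Robinson bound in the following form \cite{NSY}. Suppose that the degrees, the nearest-neighbor interactions and the time interval are bounded, with arbitrary one-site evolutions. Then the evolution of an observable on an edge differs in norm from its evolution in the neighborhood of radius $k$ by an amount that tends to zero with $1/k$, uniformly in the graph. We may therefore compute on trees of depth $k$, and let $k\to\infty$ after $N$ and before $d$. All terms $o(1)$ below refer to this order of limits.

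For a directed edge $j\to i$, remove the edge $ij$ and keep the neighborhood of radius $k$ of $j$. Consider only the directed edges for which this is a tree. In that tree put
\[
u_{j\to i}(t)=\langle\dS_j(t)\rangle,\qquad\Gamma_{j\to i}(t,t')=\langle\dS_j(t)\dS_j(t')^\top\rangle ,
\]
and define the error
\[
\varepsilon_k(t)^2=\sup_{s,s'\le t}\frac1{Nd}\sum_{j\to i}\EE_s\Big[|u_{j\to i}(s)|^2+|\Gamma_{j\to i}(s,s')-C_{x_j}(s-s')|^2\Big].
\]

In a tree of depth $k+1$, the root $j$ is coupled to at most $2d$ independent trees of depth $k$, rooted at its children $l$. Their total field has mean $v(t)U_j(t)$, where $U_j=d^{-1/2}\sum_lM_{jl}u_{l\to j}$. The matrices $M_{jl}$ are centered, and independent of each other and of the subtrees. Hence
\[
\EE_s|U_j(t)|^2\le\frac cd\sum_l\EE_s|u_{l\to j}(t)|^2 .
\]
By Duhamel's formula, removing this mean changes the root's averages up to time $t$ by at most $c\int_{-t_0}^t|v||U_j|$. By Lemma~\ref{clt}, the centered field may then be replaced, with an error $o(1)$, by a Gaussian field with kernel
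\[
v(s)v(s')\,\frac1d\sum_lM_{jl}\big(\Gamma_{l\to j}(s,s')-u_{l\to j}(s)u_{l\to j}(s')^\top\big)M_{jl}^\top .
\]
We compare this with $v(s)v(s')\cM C(s-s')$ in three steps. Replacing the parenthesis by $C_{x_l}$ costs the errors of the children. Replacing $M_{jl}C_{x_l}M_{jl}^\top$ by its mean $\cM C_{x_l}$ costs $O(d^{-1/2})$ in $L^2$. Replacing $d^{-1}\sum_lC_{x_l}$ by $C$ costs $o(1)$ in mean square over $j$, by \eqref{mix}.

Now apply \eqref{lip}, Lemma~\ref{init} and Minkowski's inequality. Each $l\to j$ is a child of at most $2d$ directed edges, so
\[
\varepsilon_{k+1}(t)\le c\int_{-t_0}^t|v(s)|\,\varepsilon_k(s)\,ds+o(1).
\]
The constant does not depend on $t_0$, because $v$ is integrable. Iterating gives $\varepsilon_k(0)\le c^{k+1}/k!+o(1)$, so $\varepsilon_k(0)\to0$. The same one-step estimate, at a root with all its neighbors, gives
\[
\frac1N\sum_i\EE_s\Tr\rho h_i\to\int\langle h\rangle_x\,\pi(dx).
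\]

It remains to treat the edges. Let $P=S_i\cdot M_{ij}S_j-m_{x_i}\cdot M_{ij}m_{x_j}$ and $O=\dS_i\cdot M_{ij}\dS_j$. Expanding in the coupling of this one edge gives
\[
\Tr\rho P=\langle P\rangle_0-\frac i{\sqrt d}\int_{-t_0}^0v(t)\big\langle[P(0),O(t)]\big\rangle_0\,dt+O(1/d),
\]
where $\langle\cdot\rangle_0$ refers to the two independent trees left when the edge is removed.

The term $\langle P\rangle_0$ is linear in $M_{ij}$, so it has mean zero over the signs. The difference $P-O$ is linear in $\dS_i$ and $\dS_j$, so its contribution to the commutator contains a factor $u_{i\to j}$ or $u_{j\to i}$. Finally,
\[
\EE_s\langle O(0)O(t)\rangle_0=\EE_s\,\Gamma_{i\to j}(0,t):\cM\Gamma_{j\to i}(0,t).
\]
Divide by $N\sqrt d$ and sum over the edges. By \eqref{mix}, $(Nd)^{-1}\sum_{ij\in G}C_{x_i}:\cM C_{x_j}\to F/2$, and \eqref{sumrule} follows.

Similarly, each parenthesis in $\mathcal G$ is $O(|u_{i\to j}(0)|+|u_{j\to i}(0)|+d^{-1/2})$, which proves the claim on $\mathcal G$.
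\end{proof}

The function $F$ is a scalar thermal kernel. Call its measure $\nu_F$. Then
\[
\int_0^\infty v\operatorname{Im}F=-\int_{\omega>0}(1-e^{-\beta\omega})\,I(\omega)\,\nu_F(d\omega),\qquad
I(\omega)=\int_0^\infty\frac{q_w(\omega-y)-q_w(\omega+y)}y\,dy .
\]
We have $I\ge0$ because $q_w$ is even and unimodal. For $\omega>w$, Jensen's inequality gives $I(\omega)\ge1/\omega$. On the other hand,
\[
\frac12\int_0^\beta\big(F[\tau]-F[\beta/2]\big)d\tau=\int_{\omega>0}\Big(\frac{1-e^{-\beta\omega}}\omega-\beta e^{-\beta\omega/2}\Big)\nu_F(d\omega),
\]
and this integrand is at most $\beta^3w^2$ when $\omega\le w$. If $\mathsf e$ denotes the right side of \eqref{sumrule}, we conclude that
\begin{equation}\label{ebound}
\cP(\mu)+\mathsf e\le\cE(\beta,\pi,\Delta)+c_\beta w^2 .
\end{equation}

\subsubsection*{3) Joining the two layers}

The labeling that minimizes $\Hcl_G$ depends on the signs, whereas Lemma~\ref{sum} concerns a fixed labeling. We close the gap with Talagrand's inequality \cite{TalConc}: if $s$ is uniform on a cube $\{\pm1\}^n$ and $A'\subset\RR^n$ is closed and convex, then
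\[
\mathbb P(s\in A')\;\EE\exp\big(\operatorname{dist}(s,A')^2/16\big)\le1 .
\]
Fix $\delta>0$ and $\kappa>4\delta^{-1}\log|\mathcal X|$. For a labeling $\mathbf x$, define
\begin{align*}
A&=\{s\in\{\pm1\}^n:\ \Tr\rho H_G-\Hcl_G(m_{\mathbf x})+\kappa\mathcal G(\rho)\le(\mathsf e+\delta)N\},\\
A'&=\{s'\in\RR^n:\ E_0(H_G)-\Hcl_G(m_{\mathbf x})\ge(\mathsf e+2\delta)N\},
\end{align*}
where $n$ is the number of signs and, in $A'$, the signs are replaced by the real numbers $s'$. The set $A'$ is convex because $E_0$ is concave.

The variable that defines $A$ is at least $-c\sqrt dN$. By Lemma~\ref{sum} its mean is at most $(\mathsf e+\delta/2)N$ for suitable large $t_0$ and $d$ and all large $N$. Thus $\mathbb P(A)$ is bounded below, uniformly in $N$ and $\mathbf x$.

Take $s\in A$ and $s'\in A'$, and use the state $\rho$ built for $s$ as a trial state at $s'$. The Cauchy--Schwarz inequality gives
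\[
\delta N\le\sqrt{\mathcal G(\rho)}\,|s-s'|-\kappa\mathcal G(\rho)\le|s-s'|^2/(4\kappa).
\]
Hence $\mathbb P(s\in A')\le e^{-\kappa\delta N/4}/\mathbb P(A)$. There are at most $|\mathcal X|^N$ labelings, so with probability tending to one
\[
E_0(H_G)\le\min_{\mathbf x}\Hcl_G(m_{\mathbf x})+(\mathsf e+2\delta)N .
\]
Both sides are $O(\sqrt dN)$, so we may take expectations. Now \eqref{univ} and \eqref{ebound} give $\limsup e_N\le\cE+c_\beta w^2+2\delta$. Since $\delta$ is arbitrary, Proposition~\ref{upper} is proved. \hfill$\blacksquare$

\subsection{Reading the layers off a Gibbs state: Proof of Proposition~\ref{lower}}

\subsubsection*{1) The perturbed model}

Fix $\beta\ge1$ and put $\eta=\beta^{-1/3}$, $\epsilon=\beta^{-2}$, $n=\lfloor\log N\rfloor$ and $\lambda=N^{-1/12}$. We add three perturbations at every site.
\begin{itemize}
\item A field $\eta z\cdot S$, where $z$ is an independent standard Gaussian vector.
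\item For each component $a$, a bath of $n$ qubits with energies $\omega=1/n,2/n,\dots,1$. A qubit with lowering operator $b$ contributes $\omega b^*b+\sqrt{\epsilon/n}\,S_a(b+b^*)$. The kernel of these baths tends to $\epsilon B$.
\item Let $\cO$ be the list of all operators $S_a$, $S_a(b+b^*)$ and $iS_a(b-b^*)$ at the site. For each $O\in\cO$ we add a classical variable $y=\pm1$ and the term $\lambda yO$.
\end{itemize}
Next we pin some of the variables $y$. Draw $K$ uniformly from $\{0,\dots,\lfloor\sqrt N\rfloor\}$, and choose $K$ of the variables independently and uniformly. Sample their values from the Gibbs state at inverse temperature $\beta$. From now on $\langle\cdot\rangle$ is the Gibbs state conditioned on these values, and operators evolve in imaginary time with its Hamiltonian. Set
\[
m_i=\langle S_i\rangle,\qquad\dS_i=S_i-m_i,\qquad C_i[\tau]=\langle\dS_i(\tau)\dS_i(0)^\top\rangle,\qquad\bar C=\frac1N\sum_iC_i .
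\]
With $c$ independent of $\beta$, we have
\begin{equation}\label{two}
\frac1N\EE\big[\langle H_N\rangle-E_0(H_N)\big]\le c\Big(\frac1\beta+\eta+\beta\epsilon\Big)+o(1),\qquad\EE\operatorname{tr}\bar C[\beta/2]\le\frac c{\beta\eta}.
\end{equation}

For the first bound, note that averaging over the pinned values restores the unpinned state. Let $p(\theta)$ be the log-partition function with $H_N$ multiplied by $\theta$, minus that of the free qubits and variables $y$. By convexity the unpinned mean of $-\beta H_N$ is at least $p(1)-p(0)$. A product trial state gives
\[
\EE p(1)\ge-\beta\,\EE E_0(H_N)-c\beta\eta N .
\]
At $\theta=0$ the sites decouple, and the Dyson series gives
\[
\EE p(0)\le N\big(\log D+c\beta\eta+c\beta^2\epsilon+o(1)\big).
\]

For the second bound, the diagonal entries of $C_i[\tau]$ are smallest at $\tau=\beta/2$, and pinning decreases them on average. In the unpinned state, $\int_0^\beta(C_i)_{aa}=-\eta^{-1}\partial m_{ia}/\partial z_{ia}$. Its mean is at most $1/\eta$, by Gaussian integration by parts.

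In the rest of this subsection, constants may depend on $\beta$ unless they refer to \eqref{two}.

\subsubsection*{2) Overlap concentration}

The next lemma holds for any Hamiltonian of the spins in place of $H_N$.

\begin{lemma}[Concentration]\label{conc}
Let $X$ be a product of a fixed number of operators $\dS_{j,a}$ at fixed times. Let $\tau'$ differ from these times modulo $\beta$, and let $f$ be bounded and measurable. In probability, uniformly in the sites that occur in $X$,
\begin{gather}
\frac1N\sum_j\big|\langle\TT\,\dS_j(\tau')X\rangle\big|\to0,\label{F1}\\
\int_0^\beta f(\tau)\Big(\frac1N\sum_j\langle\TT\,\dS_j(\tau)\dS_j(\tau')^\top X\rangle-\bar C(\tau,\tau')\langle\TT X\rangle\Big)d\tau\to0 .\label{F2}
\end{gather}
\end{lemma}

\begin{proof}
By the chain rule for entropy, the conditional mutual information of two random variables $y$ is on average at most $N^{-1/2}\log2$. This is the pinning lemma \cite{Mon,RT}. By Pinsker's inequality, their conditional covariance is on average $O(N^{-1/4})$ in absolute value.

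Take two distinct unpinned variables and expand in their two couplings. Their covariance equals $\beta^2\lambda^2(O;O')+O(\lambda^3)$, where
\[
(O;O')=\frac1\beta\int_0^\beta\langle O(\tau)O'\rangle\,d\tau-\langle O\rangle\langle O'\rangle .
\]
So $|(O;O')|$ is on average $O(N^{-1/12})$. The list $\cO$ has $O(\log N)$ elements. Hence, with probability tending to one, every operator
\[
Y=\frac1N\sum_j\alpha_j(O_j-\langle O_j\rangle),\qquad O\in\cO,\quad\alpha_j\in[-1,1],
\]
satisfies $(Y;Y)\le N^{-1/13}$.

Let $\varrho$ be the density matrix of $\langle\cdot\rangle$. Then $\|\varrho^{1/4}Y\varrho^{1/4}\|_2^2\le(Y;Y)$. For $0<s\le1/4$, interpolation between Schatten norms gives
\[
\|\varrho^sY\varrho^s\|_{1/(2s)}\le\|Y\|^{1-4s}(Y;Y)^{2s}.
\]
Choose $s\beta$ smaller than the distance from $\tau'$ to the times in $X$. By H\"older's inequality, $\langle\TT\,Y(\tau')X\rangle$ is bounded by a negative power of $N$. Taking $O=S_a$ and choosing the signs $\alpha_j$, for the real and imaginary parts separately, proves \eqref{F1}.

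Now take $\alpha_j=1$, and apply the bound to the Hermitian and anti-Hermitian parts of $S_{a'}b$. Here $b$ is the qubit of energy $\omega$ coupled to $S_a$. Expanding in the couplings of this one qubit gives
\[
\langle\TT(S_{a'}b)_j(\tau')X\rangle=-\sqrt{\frac\epsilon n}\int_0^\beta\frac{e^{-\omega\{\tau'-\tau\}}}{1+e^{-\beta\omega}}\,\langle\TT\,S_{j,a}(\tau)S_{j,a'}(\tau')X\rangle\,d\tau+O\Big(\frac1n+\lambda\Big),
\]
where $\{\cdot\}$ is the residue modulo $\beta$. The same identity holds with $X=1$. Average over $j$, divide by $\sqrt{\epsilon/n}$, and use \eqref{F1} to center the spins. This proves \eqref{F2} for $f(\tau)=e^{-\omega\{\tau'-\tau\}}$, first for $\omega$ on the grid and then for all $\omega\in(0,1]$. These functions span a dense subspace of $L^1[0,\beta]$, and the parenthesis in \eqref{F2} is bounded.
\end{proof}

\subsubsection*{3) The cavity equations}

Let $\phi_i=N^{-1/2}\sum_{j\ne i}M_{ij}S_j$ and $\chi_i=\langle\dS_i\cdot\phi_i\rangle$. Then
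\begin{equation}\label{split}
\langle H_N\rangle=\sum_i\langle h_i\rangle+\Hcl_N(m)+\frac12\sum_i\chi_i .
\end{equation}
A prime denotes the system with site $i$ removed and the same pinned values. For an unpinned site define the cavity field $x_i=\eta z_i+\langle\phi_i\rangle'$. At the $o(N)$ pinned sites put $x_i=0$.

\begin{lemma}[Cavity equations]\label{cav}
We have $\EE|x_i|\le c$. Let $\langle\cdot\rangle_x$, $m_x$ and $C_x$ be computed with the kernel $\bar\Delta=\cM\bar C+\epsilon B$. Then the four quantities
\[
m_i-m_{x_i},\qquad\langle h_i\rangle-\langle h\rangle_{x_i},\qquad\int_0^\beta|C_i-C_{x_i}|[\tau]\,d\tau,\qquad\chi_i+\int_0^\beta(C_{x_i}:\cM\bar C)[\tau]\,d\tau
\]
tend to zero in probability.
\end{lemma}

\begin{proof}
Condition on site $i$ being unpinned, an event whose probability tends to one. Let $\mathbb Q$ be the law in which the pinned values are drawn from the system without $i$. Under $\mathbb Q$, the Gaussians attached to $i$ are independent of $\langle\cdot\rangle'$, and Lemma~\ref{conc} applies to $\langle\cdot\rangle'$.

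Let $W$ be the ratio of the pinned partition functions with and without $i$, divided by the free partition function of the qubits and variables $y$ of that site. Use a trial state in which spin $i$ is maximally mixed. Since the $S_a$ are traceless, it gives $W\ge c>0$. The true law has density $W/\bar W$ with respect to $\mathbb Q$, where $\bar W\ge c$ is the mean of $W$ over the pinned values.

The terms $\lambda yO$ at site $i$ have total norm $o(1)$ and can be dropped. Expand $W$ in a Dyson series in the remaining couplings of spin $i$. By Lemma~\ref{clt}, its qubits act as a Gaussian bath with kernel $\epsilon B$. By Wick's rule for the Gaussians attached to $i$, an ordered moment of order $p$ of $\eta z_i+\phi_i$ in $\langle\cdot\rangle'$ has $L^2(\mathbb Q)$ norm at most $c^p\sqrt{p!}$. The series is therefore dominated, and $W$ is bounded in $L^2(\mathbb Q)$. This gives $\EE|x_i|\le c$. It also shows that convergence in $\mathbb Q$-probability is enough, and that we may argue term by term.

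Write $\eta z_i+\phi_i=x_i+\delta\phi$, and consider $\langle\TT\,\delta\phi(\tau_1)\cdots\delta\phi(\tau_p)\rangle'$. Decompose this polynomial in the $g_{ij}^r$ into Wiener chaoses. A term with $k\ge1$ uncontracted factors has second moment at most a constant times an average of quantities
\[
\big|\langle\TT\,\dS_{j_1}\cdots\dS_{j_k}X\rangle'\big|^2
\]
over the sites $j_1,\dots,j_k$ and those in $X$. It tends to zero by \eqref{F1}. The fully contracted terms are products of operators $\cM\big(N^{-1}\sum_j\dS_j(\tau)\dS_j(\tau')^\top\big)$, integrated against bounded deterministic functions of the times. By \eqref{F2} and dominated convergence, we may replace these operators by $\cM\bar C'$, one at a time.

Thus $\delta\phi$ obeys Wick's rule with kernel $\cM\bar C'$, and $W-Z_{x_i}(1)\to0$, where $Z$ is \eqref{imp} with kernel $\cM\bar C'+\epsilon B$. The same computation with $S_i$, $h_i$ or $S_i(\tau)S_i(0)^\top$ inserted proves the first three claims, with $\bar C'$ in place of $\bar C$.

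If we insert $\delta\phi(0)$, it must be contracted with a vertex of the series. Up to terms that tend to zero,
\[
\langle S_i\cdot\delta\phi\rangle=-\int_0^\beta(C_{x_i}+m_{x_i}m_{x_i}^\top):\cM\bar C',\qquad
m_i\cdot\langle\delta\phi\rangle=-\int_0^\beta m_{x_i}m_{x_i}^\top:\cM\bar C' .
\]
The difference of the left sides is $\chi_i$, which proves the fourth claim with $\bar C'$.

It remains to compare $\bar C$ and $\bar C'$. Insert $S_j-m'_j$ in the series and average the absolute value over $j$. By \eqref{F1}, $N^{-1}\sum_j|m_j-m_j'|\to0$. Insert $N^{-1}\sum_j(S_j-m_j')(\tau)(S_j-m'_j)(0)^\top$ and integrate against $f(\tau)$. By \eqref{F2}, $\int f\,(\bar C-\bar C')\to0$. Bounded subsets of $\cK_\beta$ are equicontinuous on compact subsets of $(0,\beta)$, so $\bar C-\bar C'\to0$ in $L^1[0,\beta]$. Lemma~\ref{one}(b) now allows us to replace $\bar C'$ by $\bar C$.
\end{proof}

\subsubsection*{4) The matching bound}

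With probability tending to one, the matrix $(M_{ij}/\sqrt N)$ has bounded operator norm. The Cauchy--Schwarz inequality then gives $\sum_{i\in V}|\chi_i|\le c\sqrt{N|V|}$ for every set $V$. So the four errors in Lemma~\ref{cav} also tend to zero in probability after their absolute values are averaged over $i$.

Restrict to a sequence of $N$ along which $e_N\to\liminf e_N$. Apply Markov's inequality to the two nonnegative variables in \eqref{two} and to $N^{-1}\sum_i|x_i|$. We can then choose, for each $N$, a realization with all the following properties.
\begin{enumerate}
\item[(i)] $\langle H_N\rangle/N\le e_N+c\beta^{-1/3}+o(1)$ and $\operatorname{tr}\bar C[\beta/2]\le c\beta^{-2/3}$, with $c$ independent of $\beta$.
\item[(ii)] The averaged errors of Lemma~\ref{cav} tend to zero, and $N^{-1}\sum_i|x_i|$ is bounded.
\item[(iii)] $\Hcl_N(m)/N\ge\cP(\mu_N)-o(1)$, where $\mu_N$ is the empirical law of the $m_i$ (Lemma~\ref{classical}).
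\end{enumerate}

Along a subsequence, the empirical law of the $x_i$ converges to some $\pi$ with a finite first moment. By Lemma~\ref{one}(b), the kernels $N^{-1}\sum_iC_{x_i}$ are uniformly Lipschitz. So we may assume that they converge uniformly to some $C\in\cK_\beta$. By (ii), $\bar C\to C$ in $L^1$, and hence also at $\tau=\beta/2$.

Put $\Delta=\cM C+\epsilon B$. Lemma~\ref{one}(b) gives $C=\int C_x\,\pi(dx)$, with $C_x$ computed from $\Delta$. Thus $(\beta,\pi,\Delta)$ is admissible, and $\mu_N\to\mu$. Passing to the limit in \eqref{split},
\[
\liminf_Ne_N+c\beta^{-1/3}\ \ge\ \cP(\mu)+\int\langle h\rangle_x\,\pi(dx)-\frac12\int_0^\beta F[\tau]\,d\tau\ =\ \cE(\beta,\pi,\Delta)-\frac\beta2F[\beta/2].
\]
The matrix $C[\beta/2]$ is positive semidefinite, so (i) gives $\beta F[\beta/2]\le c\beta\cdot\beta^{-4/3}=c\beta^{-1/3}$. This proves Proposition~\ref{lower}, and with it Theorem~\ref{main}. \hfill$\blacksquare$

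\appendix
\section{Auxiliary results on the two layers}

\begin{lemma}\label{classical}
The limit $\cP(\mu)$ exists, depends only on $\mu$, and is weakly continuous. With probability tending to one, $\Hcl_N(u)/N\ge\cP(\mu_u)-o(1)$ simultaneously for all $u$, where $\mu_u$ is the empirical law of $u$.
\end{lemma}

\begin{proof}
The matrix $(M_{ij}/\sqrt N)$ has bounded norm, in expectation and with probability tending to one. So the normalized minimum over rearrangements is Lipschitz in $\mu_u$ for the Wasserstein distance $W_2$. It is therefore enough to prove convergence when $\mu$ has finite support and rational weights, and $N$ is a multiple of their denominator.

We use the argument of \cite{GT}. Add diagonal terms to $\Hcl_N$, at a cost $O(\sqrt N)$, so that its covariance is exactly $\frac N2Q:\cM Q$ with $Q=N^{-1}\sum_iu_iu_i'^\top$. Split the sites into two blocks, and keep only the configurations with empirical law $\mu$ on each block. By \eqref{convex}, the form $Q:\cM Q$ is convex. So the covariance is at most that of two independent blocks, and the variances are equal. Slepian's lemma shows that the expected minimum is subadditive, and the limit exists.

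The last claim follows from Gaussian concentration and a finite net of measures.
\end{proof}

\begin{lemma}\label{clt}
Let $\phi=\sum_j\phi_j$ be a sum of $O(n)$ centered fields on independent systems, with $\|\phi_j\|\le c/\sqrt n$. Work either in real time, or in imaginary time with Gibbs states. Couple $\phi$ to bounded operators of another system over a bounded time interval. As $n\to\infty$, the correlation functions of that system differ by $o(1)$ from those given by Wick's rule with the two-point function of $\phi$. The error is uniform in the fields.
\end{lemma}

\begin{proof}
Expand an ordered moment of order $p$ according to which indices $j$ coincide. Partitions with a singleton contribute zero. A block of size $k$ contributes at most $cn(c/\sqrt n)^k$, using H\"older's inequality in imaginary time. So only pairings survive, up to $O(n^{-1/2})$.

The exponential generating function of these bounds is $\exp\big(cn(e^{c\theta/\sqrt n}-1-c\theta/\sqrt n)\big)$. For every $\theta$ it is bounded in $n$, so the Dyson series is dominated.
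\end{proof}

\begin{lemma}\label{one}
Let $\Delta,\Delta'$ range over a bounded subset of $\cK_\beta$.
\begin{enumerate}
\item[(a)] $Z_x(1)\ge\Tr e^{-\beta h_x}$ and $C_x\in\cK_\beta$.
\item[(b)] The quantities $m_x$, $\langle h\rangle_x$ and $C_x[\tau]$ are bounded and uniformly Lipschitz in $(x,\Delta)\in\RR^\ell\times L^1[0,\beta]$. As a function of $\tau$, $C_x$ has Lipschitz constant at most $c(1+|x|)$. The difference of the kernels $C_x$ for $\Delta$ and $\Delta'$ has Lipschitz constant at most $c(1+|x|)\|\Delta-\Delta'\|$.
\item[(c)] Let $\phi$ be a Gaussian field with kernel $\Delta(t-t')$. There is a unit vector $\Psi$ in $\mathbb C^D\otimes\mathbb C^D\otimes{\rm Fock}$ such that, under the evolution by $h+\tilde x\cdot S+\dS\cdot\phi(t)$ from time $0$,
\[
\langle\dS(t)\rangle=0,\qquad\langle h(t)\rangle=\langle h\rangle_x,\qquad\langle\dS(t)\dS(t')^\top\rangle=C_x(t-t').
\]
\end{enumerate}
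\end{lemma}

\begin{proof}
(a) Discretize the measure of $\Delta$, and realize each pair of atoms $\pm\omega$ by many weakly coupled thermal qubits. By Lemma~\ref{clt}, \eqref{imp} is then a uniform limit of correlation functions of finite Gibbs states. For those, the two claims are the Peierls--Bogoliubov inequality and the spectral representation.

(b) In these finite Gibbs states all averages, and their derivatives in $x$, are bounded. Next divide \eqref{imp} by $\Tr e^{-\beta h_x}$. The term of order $p$ is a $p$-linear form in $\Delta$, with coefficients bounded by $c^p/p!$ uniformly in $x$. Moving $\tau$ by $s$ changes the integrand by a relative amount $O((1+|x|)s)$, unless one of the $2p$ integration times is crossed. That happens on a set of relative measure $O(ps)$. The denominator is at least $1$ by (a), and the remaining claims follow.

(c) This is the thermal vector of the spin-boson model; see \cite{DJP} for the general theory. We recall its construction. Take $\xi(z)=e^{i\omega z}$ in $L^2(\nu)$, and suppose first that $\nu$ has compact support. Then $\phi(z)=\mathfrak a(\xi(\bar z))+\mathfrak a^*(\xi(z))$ is entire. The Dyson series $U(z,z')$ of the Hamiltonian converges on vectors with finitely many particles, since its term of order $p$ is $O(c^p/\sqrt{p!})$. It does not depend on the path from $z'$ to $z$.

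Let $\Psi$ be the normalization of $U(0,i\beta/2)\sum_ke_k\otimes e_k\otimes\Omega$, where $(e_k)$ is an orthonormal basis and $\Omega$ is the vacuum. A correlation function in $\Psi$ is a Wick series along a contour from $i\beta/2$ to $-i\beta/2$. Because $\Delta(z-i\beta)=\Delta(-z)^\top$ and the trace is cyclic, the series is unchanged when both ends of the contour are shifted by the same amount. So it depends only on time differences, and at imaginary times it is given by \eqref{imp}. Analytic continuation proves the claim.

For general $\nu$, cut off the high frequencies. After Wick ordering, $\Psi$ involves only the vectors $\xi(is)$ with $0\le s\le\beta/2$ and the values $\Delta[\tau]$. It therefore converges in norm when the cutoff is removed, and the real-time propagators converge strongly.
\end{proof}

\begin{lemma}\label{persist}
Let $(\beta,\pi,\Delta)$ be admissible and $r>0$. There are $w\in(0,r)$, a finitely supported $\pi'$ with $W_1(\pi,\pi')\le r$, and $\Delta'\in\cK_\beta$ with $\|\Delta'-\Delta\|\le r$, such that $\Delta'-L_w\cM C'\in\cK_\beta$. Here $C'$ is computed from $\pi'$ and $\Delta'$.
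\end{lemma}

\begin{proof}
Let $E$ be the closed real span of $\cK_\beta$. Let $E_1\subset E$ consist of the kernels whose measure has a bounded Hermitian density supported in $[-1,1]$.

We claim that $E_1$ is dense in $E$. A continuous linear functional on $E$ acts as
\[
\Delta\mapsto\int(1+e^{-\beta\omega})\operatorname{tr}\big(\psi(\omega)\,\nu(d\omega)\big),
\]
where $\psi$ is real analytic and Hermitian, and $\psi(-\omega)=\psi(\omega)^\top$. Suppose that it vanishes on $E_1$. Testing it on the density $\psi\mathbf 1_{[-1,1]}/(1+e^{-\beta\omega})$ shows that $\psi=0$ on $[-1,1]$, hence everywhere. The claim follows from the Hahn--Banach theorem.

Let $\Theta(\Delta')=\cM\int C_x\,\pi(dx)$, with $C_x$ computed from $\Delta'$, and put $X=\Delta-\Theta(\Delta)$. We may assume that $r\le1$ is small. Let $\mathcal B_r=\{\Delta'\in\cK_\beta:\|\Delta'-\Delta\|\le r\}$. By Lemma~\ref{one}(b) and the Arzel\`a--Ascoli theorem, the functions
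\[
f(\Delta')=\big(\Theta(\Delta')-\Theta(\Delta)\big)/r,\qquad\Delta'\in\mathcal B_r,
\]
lie in a compact subset of $E$ that does not depend on $r$. A partition of unity gives a continuous map $\Pi$ from this set into the convex hull of finitely many elements of $E_1$, with $\|\Pi f-f\|\le1/2$. Since $X-\epsilon B\in\cK_\beta$, we have $X-r\Pi f\in\cK_\beta$ for all such $f$ once $r$ is small.

Now choose $w$ and $\pi'$ so that $\Theta'(\Delta')=L_w\cM\int C_x\,\pi'(dx)$ is within $r/2$ of $\Theta(\Delta')$ on $\mathcal B_r$. The map
\[
\Delta'\mapsto\Theta'(\Delta')+X-r\,\Pi f(\Delta')
\]
takes values in $\cK_\beta$, at distance at most $r/2+r/2$ from $\Delta$. It is continuous on the closed convex set $\mathcal B_r$, and its image is relatively compact. Schauder's theorem gives a fixed point, which has the required property.
\end{proof}

\end{document}
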